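\documentclass[10pt,oneside]{amsart}
\usepackage[paper=a4paper,text={136mm,213mm},centering]{geometry}
\usepackage{amssymb,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{assertion}{Assertion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\cP{\mathcal{P}}
\def\cH{\mathcal{H}}
\def\Ker{\operatorname{Ker}}
\def\Hom{\operatorname{Hom}}
\def\sign{\operatorname{sign}}
\def\Int{\operatorname{int}}
\def\setminus{\smallsetminus}

\begin{document}

\title[Embedding 3-manifolds in the 4-sphere]{Capped surfaces, unitary representations, and embedding 3-manifolds in the 4-sphere}
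\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how a 3-manifold constrains the fundamental group of a homology 4-sphere which contains it. We construct hyperbolic rational homology 3-spheres that embed smoothly in integral homology 4-spheres but have no locally flat embedding in the 4-sphere. The number of generators required of the ambient fundamental group can be made arbitrarily large. The examples are built from capped surfaces with one cap on each side of a 3-manifold. For the obstruction, we use signatures to control the 3-group covers of any possible complementary region, and we show that this control forces unitary representations to extend over the region.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem in low dimensional topology asks which closed 3-manifolds embed in~$S^4$ \cite[Problem~3.20]{Kirby}. In the locally flat category, Freedman proved that every integral homology 3-sphere does~\cite{Freedman}. For other 3-manifolds there are obstructions from the first homology and the linking form, due to Hantzsche~\cite{Hantzsche} and to Kawauchi and Kojima~\cite{KawauchiKojima}, and from signatures of covers, due to Gilmer and Livingston~\cite{GL}. Accounts of the subject can be found in \cite{BudneyBurton,Hillman}.

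These obstructions use only the homology of~$S^4$. They apply without change to any \emph{homology 4-sphere}, that is, any closed 4-manifold with the integral homology of~$S^4$. One is thus led to ask whether simple connectivity matters at all.

\begin{question}
If a closed 3-manifold has a locally flat embedding in a homology 4-sphere, does it have one in~$S^4$?
\end{question}

McDonald~\cite{McDonald1} answered the smooth analog in the negative, using instanton theoretic work of Daemi~\cite{Daemi}; see also~\cite{McDonald2}. His examples are integral homology 3-spheres, so all of them have locally flat embeddings in~$S^4$. To our knowledge the question above has remained open.

\subsubsection*{Embeddings in homology 4-spheres}

We show that the answer is no, even for rational homology spheres, and even if the given embedding is smooth.

\begin{theoremalpha}\label{thm:A}
There are infinitely many hyperbolic rational homology 3-spheres $M$ with $H_1(M)\cong(\Z_3)^4$ such that $M$ embeds smoothly in a smooth homology 4-sphere, but has no locally flat embedding in~$S^4$.
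\end{theoremalpha}

The method also produces 3-manifolds for which the ambient group has to be large.

\begin{theoremalpha}\label{thm:B}
Let $m$ be a positive integer and $H$ a finite group. For each of the following properties, there is a hyperbolic rational homology 3-sphere $M$ which embeds smoothly in a smooth homology 4-sphere, and for which every locally flat embedding in a homology 4-sphere $\Sigma$ has that property.
\begin{enumerate}
\item The group $\pi_1\Sigma$ cannot be generated by fewer than $m$ elements.
\item Some subgroup of the image of $\pi_1M\to\pi_1\Sigma$ maps onto~$H$.
\end{enumerate}
\end{theoremalpha}

By~(1), the answer to the question remains negative when $S^4$ is replaced by any finite collection of homology 4-spheres. Both theorems follow from a general construction, Theorem~\ref{thm:construction}, and a general obstruction, Theorem~\ref{thm:obstruction}.

\subsubsection*{Construction from capped surfaces}

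Our starting point is the approach of Cha and Kim to doubly slice knots~\cite{ChaKim}, which builds on~\cite{Kim}; see~\cite{KimKim} for recent work in that direction. They construct the two halves of a 4-dimensional object from capped surfaces and gropes in the middle 3-manifold, by operations which do not enlarge the fundamental group of either half. The group of the union can then be read off in dimension three. Other possible halves are controlled by satellite operations with large signatures, together with an induction along a commutator series.

Cha and Kim use this control to make the group of the union as small as possible. We use it to keep a prescribed quotient alive. Let $F$ be a free product of copies of~$\Z_3$. We begin with a 3-manifold which bounds two rational homology balls whose groups map onto~$F$. The gluing is a variant of Zeeman's twist spinning~\cite{Zeeman}. It is chosen so that the two maps to $F$ are independent on first homology, but agree in a perfect quotient of $F$ such as~$A_5$. (Fiber products over perfect groups were exploited in a similar way by Platonov and Tavgen'~\cite{PT}.) We then perform surgery on the boundaries of capped surfaces with one cap in each ball. The groups of the two balls do not change, but their covers associated to the finite 3-group quotients of $F$ become negative definite.

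\subsubsection*{Extending unitary representations}

Suppose the resulting manifold $M$ is embedded in another homology 4-sphere. As in~\cite{GL}, Casson--Gordon signatures determine the induced splitting of~$H_1(M)$. Definiteness then forces every finite 3-group quotient of $F$ to extend over the corresponding complementary region. This alone gives no contradiction, since the group of a homology sphere has no nontrivial solvable quotient. The following result lets us pass from 3-groups to groups such as~$A_5$.

\begin{theoremalpha}\label{thm:C}
Let $p$ be a prime, and let $F$ be a free product of finitely many copies of~$\Z_p$. Suppose $f\colon F\to G$ is a homomorphism to a finitely generated group such that
\begin{enumerate}
\item $f_*\colon H_1(F)\to H_1(G)$ is surjective, and
\item every homomorphism of $F$ to a finite $p$-group factors through~$f$.
\end{enumerate}
Then every homomorphism $F\to U(n)$ factors through~$f$.
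\end{theoremalpha}

The model for Theorem~\ref{thm:C} is the degree argument of Gerstenhaber and Rothaus~\cite{GR}, which has been used to extend representations over cobordisms without 3-handles \cite{Gordon,DLVW,Agol}. That argument needs a presentation with no more new relations than new generators, and a complementary region need not provide one. We use instead the mod~2 degree of one algebraic piece of the representation space, and compute it by Borel's localization method~\cite{Borel}. Real algebraic sets of representations also play a central role in~\cite{Agol}, and Howie~\cite{Howie} used an equivariant degree argument for free products of cyclic groups. Theorem~\ref{thm:C} is proven in Section~\ref{sec:extension}, which does not depend on the topological parts of the paper.

\subsubsection*{Conventions}

Manifolds are compact and oriented, and 4-manifolds are topological unless they are said to be smooth. We write $\Z_p$ for $\Z/p\Z$. Homology has integer coefficients unless others are shown.

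\section{Definite fillings and rigid splittings}\label{sec:fillings}

In this section we define the structure which our examples will carry, and prove its elementary properties.

\subsection{Preliminaries: prime power covers and signatures}\label{sec:prelim}

For a prime $p$ and a group $G$, let
\[
\cP^0G=G,\qquad \cP^{n+1}G=\Ker\{\cP^nG\to H_1(\cP^nG;\Z_p)\}.
\]
This is the mixed-coefficient commutator series of \cite{Cha,ChaKim} with all coefficients equal to~$\Z_p$. Its terms are characteristic subgroups. If $G$ is finitely generated, then $G/\cP^nG$ is a finite $p$-group. Every homomorphism of $G$ to a finite $p$-group kills some~$\cP^nG$. We will also use the fact that a subset of a finite $p$-group which generates the abelianization generates the group.

The next estimate is standard.

\begin{lemma}\label{lem:covers}
Let $(X,A)$ be a pair of compact ANRs. Let $\widetilde X$ be the cover associated to a homomorphism of $\pi_1X$ to a finite $p$-group $P$, and let $\widetilde A$ be the preimage of~$A$. Then
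\[
\dim H_i(\widetilde X,\widetilde A;\Q)\le\dim H_i(\widetilde X,\widetilde A;\Z_p)\le|P|\cdot\dim H_i(X,A;\Z_p).
\]
\end{lemma}

\begin{proof}
The first inequality follows from universal coefficients. For the second, note that $\Z_p[P]$ has a composition series of length $|P|$ whose quotients are trivial modules, and apply the long exact coefficient sequences.
\end{proof}

The signature of closed topological manifolds is multiplicative under finite covers~\cite{Schafer}. Let $M$ be a closed 3-manifold, possibly disconnected, and let $\chi\in H^1(M;\Z_3)$. For some $r>0$, the union of $r$ copies of $M$ bounds a 4-manifold $X$ over which $\chi$ extends. Let $\widetilde X$ be the associated 3-fold cover. By multiplicativity and Novikov additivity, the number
\[
\sigma(M,\chi)=\frac1{2r}\bigl(\sign\widetilde X-3\sign X\bigr)
\]
depends only on $(M,\chi)$. Up to a sign convention it is the Casson--Gordon invariant~\cite{CG}. It is additive under disjoint union, changes sign with the orientation, and vanishes for $\chi=0$.

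Let $M(J)$ be the zero surgery on a knot~$J$. For $\chi\ne0$, $\sigma(M(J),\chi)$ equals the Levine--Tristram signature of $J$ at $e^{2\pi i/3}$, up to a universal sign~\cite{CG}. Thus connected sums of trefoils realize every even integer as $\sigma(M(J),\chi)$.

\begin{lemma}\label{lem:bound}
Let $X$ be a 4-manifold, let $\chi\in H^1(X;\Z_3)$, and let $\partial_0X$ be a possibly empty union of components of~$\partial X$. Then
\[
|\sigma(\partial X,\chi)|\le3\dim H_2(X,\partial_0X;\Z_3).
\]
\end{lemma}

\begin{proof}
Let $b$ be the dimension on the right. The intersection form vanishes on classes from $\partial_0X$, so its rank is at most $\dim H_2(X,\partial_0X;\Q)\le b$. Likewise $|\sign\widetilde X|\le3b$, by Lemma~\ref{lem:covers}.
\end{proof}

\subsection{Definite fillings}

Until the end of Section~\ref{sec:obstructions} we take $p=3$, and for a positive integer $g$ we write
\[
F=\langle x_1,\ldots,x_g\mid x_1^3,\ldots,x_g^3\rangle,\qquad F_n=\cP^nF.
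\]
Thus $F/F_1=H_1(F)=(\Z_3)^g$. For $n\ge1$ the group $F_n$ is free, by the Kurosh subgroup theorem. When a space $X$ is given with a homomorphism $\pi_1X\to F/F_n$, or $\pi_1X\to F$, we denote the associated $F/F_n$-cover by~$X_n$.

\begin{definition}\label{def:filling}
Let $M$ be a rational homology 3-sphere and $\phi\colon\pi_1M\to F$ an epimorphism. A \emph{definite filling} of $(M,\phi)$ is a smooth rational homology 4-ball $W$ bounded by $M$, together with an extension of $\phi$ over $\pi_1W$, which satisfies the following.
\begin{enumerate}[label=(D\arabic*)]
\item $H_1(M)\to H_1(W)$ is surjective, and $H_1(W)\to H_1(F)$ is an isomorphism.
\item $H_1(W_n;\Q)\to H_1(F_n;\Q)$ is an isomorphism for all~$n$.
\item The intersection form on $H_2(W_n;\Q)$ is negative definite for all~$n$.
\end{enumerate}
\end{definition}

\begin{definition}\label{def:rigid}
A \emph{rigid splitting} of a rational homology 3-sphere $M$ is a pair of epimorphisms $\phi_\pm\colon\pi_1M\to F$ which satisfies the following.
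\begin{enumerate}[label=(R\arabic*)]
\item The induced map $H_1(M)\to H_1(F)\oplus H_1(F)$ is an isomorphism.
\item Each $(M,\phi_\pm)$ has a definite filling~$W_\pm$.
\item If $\chi\in H^1(M;\Z_3)$ factors through neither $\phi_+$ nor $\phi_-$, then $|\sigma(M,\chi)|>6g$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:embeds}
If $M$ has a rigid splitting, then $M$ embeds smoothly in a smooth homology 4-sphere.
\end{lemma}

\begin{proof}
Let $\Sigma=W_+\cup_M-W_-$. By (R1), (D1) and the Mayer--Vietoris sequence, $H_1(\Sigma)=0$. The Euler characteristic of $\Sigma$ is~$2$. By Poincar\'e duality, $\Sigma$ is a homology 4-sphere.
\end{proof}

\begin{lemma}[Hyperbolization]\label{lem:hyperbolic}
Let $\phi_\pm$ be a rigid splitting of~$M$. Then there are a closed hyperbolic 3-manifold $M'$ and a degree one homology equivalence $j\colon M'\to M$ such that $\phi_\pm j_*$ is a rigid splitting of $M'$, and $\sigma(M',j^*\chi)=\sigma(M,\chi)$ for all~$\chi$.
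\end{lemma}

\begin{proof}
Ruberman~\cite{Ruberman} proved that for every closed oriented 3-manifold $M$ there is a smooth homology cobordism $X$ from $M$ to a hyperbolic manifold $M'$ which is invertible, in the sense that $X\cup_{M'}X'\cong M\times[0,1]$ for some cobordism~$X'$. Projection gives a retraction $X\to M$. Its restriction $j$ to $M'$ is a homology equivalence of degree one, so $j_*$ is surjective on fundamental groups and (R1) holds. Lemma~\ref{lem:bound} gives the equality of signatures, and hence~(R3).

The retraction extends $\phi_\pm$ over $W'_\pm=W_\pm\cup_MX$. We have $H_*(W'_\pm,W_\pm)=0$. By Lemma~\ref{lem:covers}, the inclusion of the $F/F_n$-covers is an isomorphism on rational homology. It preserves intersection numbers, so $W'_\pm$ is a definite filling.
\end{proof}

\section{Construction of examples}\label{sec:construction}

In this section we construct rigid splittings whose two homomorphisms agree in a given quotient of~$F$.

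\begin{definition}
An epimorphism $q\colon F\to Q$ is \emph{admissible} if there is an element $w\in Q$ such that $w\,q(x_i)\,w^{-1}=q(x_i)^{-1}$ for all~$i$.
\end{definition}

For example, let $g$ be even. Then
\begin{equation}\label{eq:alternating}
q(x_i)=(1,\,2i,\,2i+1),\qquad w=(2,3)(4,5)\cdots(2g,2g+1)
\end{equation}
define an admissible epimorphism onto the alternating group~$A_{2g+1}$.

\begin{theorem}\label{thm:construction}
For every admissible $q\colon F\to Q$, there are infinitely many hyperbolic rational homology 3-spheres which have a rigid splitting $\phi_\pm$ with $q\phi_+=q\phi_-$.
\end{theorem}

The three subsections below arrange (R3), (R1) and (R2), in this order.

\subsection{Satellite operations}

Let $L$ be the double cover of $S^3$ branched along the connected sum of $g$ trefoils. It is a connected sum of $g$ lens spaces with group~$\Z_3$. The covering involution $\iota$ preserves the orientation, and it acts by inversion on the group of each summand. Using a basepoint on the branch set, we identify $\pi_1L$ with $F$ so that $\iota_*(x_i)=x_i^{-1}$.

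List the nonzero elements of $H_1(L)$ as $v_1,\ldots,v_N$. Choose framed knots $\eta_k\subset L$ representing the~$v_k$. By general position we may assume that the $2N$ knots $\eta_k$, $\iota(\eta_k)$ are pairwise disjoint and miss the branch set. Let $A$ be a positive integer, and choose knots $J_k\subset S^3$ with
\[
\sigma(M(J_k),\chi)=2^kA\quad\text{for }\chi\ne0.
\]
Replace a tubular neighborhood of $\eta_k$ by the exterior of $J_k$, respecting orientations. Here the meridian of $\eta_k$ is identified with the zero framed longitude of $J_k$, and the longitude of $\eta_k$ with the meridian of~$J_k$. Perform the image of this operation under $\iota$ along~$\iota(\eta_k)$. Call the result~$Y$.

The involution $\iota$ extends to~$Y$. The usual maps of knot exteriors onto solid tori give an equivariant degree one homology equivalence $Y\to L$. Let $\psi\colon\pi_1Y\to F$ be the induced epimorphism. We identify the homology groups of $Y$ and~$L$. Lemma~\ref{lem:covers}, applied to the mapping cylinder, shows that $\psi$ induces isomorphisms
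\begin{equation}\label{eq:Ycovers}
H_1(Y_n;\Q)\cong H_1(L_n;\Q)=H_1(F_n;\Q).
\end{equation}

\begin{lemma}\label{lem:separate}
There is a constant $c$, independent of $A$, such that
\[
|\sigma(Y,\chi_0)-\sigma(Y,\chi_1)|\ge4A-c
\]
whenever $\chi_0,\chi_1\in H^1(Y;\Z_3)$ and $\chi_0\ne\pm\chi_1$.
\end{lemma}

\begin{proof}
Let $\partial_0X$ be the disjoint union of $L$ and two copies of each~$M(J_k)$. In the top level of $\partial_0X\times[0,1]$, identify the neighborhoods of $\eta_k$ and $\iota(\eta_k)$ with the surgery solid tori of the two copies of~$M(J_k)$. This gives a cobordism $X$ from $\partial_0X$ to~$Y$. By Mayer--Vietoris, $H_2(X,\partial_0X;\Z_3)$ has dimension~$2N$. A class $\chi\in H^1(L;\Z_3)$ extends over $X$, and the extension is nonzero on $M(J_k)$ exactly when $\chi(v_k)\ne0$. By Lemma~\ref{lem:bound},
\[
\Bigl|\sigma(Y,\chi)-\sigma(L,\chi)-2A\sum_{\chi(v_k)\ne0}2^k\Bigr|\le6N.
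\]
If $\chi_0\ne\pm\chi_1$, then $\chi_0$ and $\chi_1$ have different kernels, since the only units of $\Z_3$ are~$\pm1$. The corresponding sums of powers of two are then distinct even integers. So we may take $c=12N+2\max_\chi|\sigma(L,\chi)|$.
\end{proof}

\subsection{Two product fillings}

Choose $\widetilde w\in\pi_1Y$ with $q\psi(\widetilde w)=w$. Compose $\iota$ with a diffeomorphism which pushes the basepoint around a loop, and isotope the result near the basepoint. In this way we obtain an orientation preserving diffeomorphism $h$ of $Y$ which is the identity on a ball about the basepoint and satisfies
\[
h_*(y)=\widetilde w\,\iota_*(y)\,\widetilde w^{-1}\quad\text{for }y\in\pi_1Y.
\]
It acts by $-1$ on~$H_1(Y)$. The homomorphism $F\to Q$ given by $x\mapsto w\,q(\iota_*x)\,w^{-1}$ agrees with $q$ on each~$x_i$. Hence
\begin{equation}\label{eq:agree}
q\psi h_*=q\psi.
\end{equation}

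Let $Y^\circ$ be $Y$ with the interior of this ball removed, and put
\[
V=Y^\circ\times[0,1],\qquad K=\partial V\cong(-Y)\#Y.
\]
Let $\widehat h\colon K\to K$ be $h$ on $Y^\circ\times1$ and the identity elsewhere. Let $V_+$ and $V_-$ be two copies of $V$, regarded as fillings of $K$ by means of the identity and of $\widehat h\colon K\to\partial V$, respectively. Using $\psi\colon\pi_1V_\pm=\pi_1Y\to F$, we obtain two epimorphisms on $\pi_1K=\pi_1Y*\pi_1Y$, namely
\[
\phi_+=(\psi,\psi),\qquad\phi_-=(\psi,\psi h_*).
\]
By~\eqref{eq:agree}, $q\phi_+=q\phi_-$. On $H_1(K)=H_1(F)\oplus H_1(F)$ they are given by
\begin{equation}\label{eq:H1}
\phi_\pm(a,b)=a\pm b.
\end{equation}
Since $2$ is invertible in $\Z_3$, (R1) holds for~$K$.

A class $\chi=(\chi_0,\chi_1)\in H^1(K;\Z_3)$ factors through $\phi_\pm$ exactly when $\chi_1=\pm\chi_0$. The invariant $\sigma$ is additive under connected sum, by Lemma~\ref{lem:bound} applied to a 1-handle cobordism. Therefore Lemma~\ref{lem:separate} gives
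\begin{equation}\label{eq:Ksignature}
|\sigma(K,\chi)|\ge4A-c\quad\text{if $\chi$ factors through neither $\phi_+$ nor $\phi_-$.}
\end{equation}

\subsection{Capped surfaces and blowing down}

The covers of $V_\pm$ have zero intersection form. We now make these forms definite, on both sides at once, without changing the fundamental groups.

Choose disjoint properly embedded arcs $\gamma_1,\ldots,\gamma_g$ in $Y^\circ$ which generate $H_1(Y^\circ,\partial Y^\circ)=H_1(F)$. Each $\gamma_j\times[0,1]$ is a properly embedded disk in~$V$. For $1\le i,j\le g$, take parallel copies
\[
D^+_{ij}\subset V_+\ \text{ of }\gamma_j\times[0,1],\qquad D^-_{ij}\subset V_-\ \text{ of }\gamma_i\times[0,1],
\]
such that the disks on each side are pairwise disjoint. Let $\beta_{ij}=\partial D^+_{ij}$ and $\alpha_{ij}=\partial D^-_{ij}$. These are knots in $K$, framed by their disks. Their homology classes are $(\gamma_j,-\gamma_j)$ and $(\gamma_i,\gamma_i)$, up to sign. By~\eqref{eq:H1},
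\begin{equation}\label{eq:classes}
\phi_+(\alpha_{ij})=\pm2\gamma_i,\qquad\phi_-(\beta_{ij})=\pm2\gamma_j\qquad\text{in }H_1(F).
\end{equation}

After an isotopy of the disks $D^-_{ij}$, we may assume that $\alpha_{ij}$ meets $\beta_{ij}$ in one point, and that the curves are otherwise disjoint. Plumb the framing annuli of $\alpha_{ij}$ and $\beta_{ij}$ at this point. We obtain disjoint once-punctured tori $T_{ij}\subset K$. Each is a capped surface, with the cap $D^+_{ij}$ in $V_+$ and the dual cap $D^-_{ij}$ in~$V_-$.

Cut $T_{ij}$ along $\beta_{ij}$, attach two parallel copies of $D^+_{ij}$, and push the interior of the result into~$V_+$. This is the asymmetric contraction used in~\cite{ChaKim}. It produces disjoint smooth disks $\Delta^+_{ij}\subset V_+$ bounded by the knots~$\partial T_{ij}$. Contracting along the other caps gives disjoint disks $\Delta^-_{ij}\subset V_-$ with the same boundaries. Since $V_\pm$ is a rational homology ball, these disks induce the Seifert framing.

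Let $M$ be the result of $+1$ surgery on all the knots $\partial T_{ij}$, and let $E$ be the trace of the surgery. The surgery link is a boundary link, so its linking matrix is the identity, and the inclusions induce isomorphisms $H_1(K)\cong H_1(E)\cong H_1(M)$. Both $\pi_1K$ and $\pi_1M$ map onto~$\pi_1E$. The surgery curves are null-homotopic in $V_\pm$, so each $\phi_\pm$ descends to~$\pi_1E$. We use the same symbols for the resulting epimorphisms
\[
\phi_\pm\colon\pi_1M\to F.
\]
They satisfy (R1), and $q\phi_+=q\phi_-$.

The disks $\Delta^\pm_{ij}$ and the cores of the 2-handles form disjoint smooth spheres $S_{ij}$ of square $+1$ in $V_\pm\cup_KE$. Blow them down to obtain $W_\pm$, so that
\[
V_\pm\cup_KE\cong W_\pm\mathbin{\#}g^2\,\C P^2,\qquad\partial W_\pm=M.
\]

\begin{proposition}\label{prop:definite}
The manifold $W_\pm$ is a definite filling of $(M,\phi_\pm)$.
\end{proposition}

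\begin{proof}
We treat $W=W_+$ and omit the sign from the notation. The other case follows by exchanging $\alpha$ with $\beta$ and $i$ with~$j$.

The space $V\cup E$ is homotopy equivalent to the wedge of $V$ and the spheres~$S_{ij}$. Thus $W$ is a rational homology ball with $\pi_1W=\pi_1Y$. Condition (D1) is immediate, and (D2) is~\eqref{eq:Ycovers}. To prove (D3), fix $n$ and let $P=F/F_n$.

\begin{assertion}
The lifts of the disks $\Delta_{ij}$ span $\cH=H_2(V_n,\partial V_n;\Q)$.
\end{assertion}

The product structure identifies $\cH$ with $H_1(Y^\circ_n,\partial Y^\circ_n;\Q)$. By the choice of the arcs, $H_1(Y^\circ,\partial Y^\circ\cup\bigcup\gamma_j;\Z_3)=0$. By Lemma~\ref{lem:covers}, it follows that $\cH$ is generated as a left $\Q[P]$-module by classes $d_1,\ldots,d_g$, where $d_j$ is a lift of $\gamma_j\times[0,1]$.

Relative to the boundary, $\Delta_{ij}$ consists of two oppositely oriented copies of $\gamma_j\times[0,1]$. They are joined by a band in $K$ which runs once along~$\alpha_{ij}$. Hence some lift of $\Delta_{ij}$ represents $\pm(1-a_{ij})d_j$, where $a_{ij}\in P$ is conjugate to the image of~$\alpha_{ij}^{\pm1}$. Fix~$j$. By~\eqref{eq:classes}, the elements $a_{1j},\ldots,a_{gj}$ generate $H_1(P)$, and so they generate~$P$. Consequently the elements $1-a_{ij}$ generate the augmentation ideal $I\subset\Q[P]$ as a left ideal. The lifts of the $\Delta_{ij}$ therefore span $\sum_jId_j=I\cH$. Finally, $\cH/I\cH\cong H_2(V,\partial V;\Q)=0$. This proves the assertion.

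The lifts $S$ of the spheres $S_{ij}$ are orthonormal, and $H_2((V\cup E)_n;\Q)$ is the direct sum of their span and $H_2(V_n;\Q)$. The space $H_2(W_n;\Q)$ is their orthogonal complement. It consists of the classes
\[
y'=y-\sum_S(y\cdot S)\,S,\qquad y\in H_2(V_n;\Q).
\]
Since $V_n$ is a product with an interval, $y\cdot y=0$. Hence $y'\cdot y'=-\sum_S(y\cdot S)^2$. The number $y\cdot S$ is the intersection number of $y$ with the corresponding lift of~$\Delta_{ij}$. By the assertion and Poincar\'e--Lefschetz duality, one of these numbers is nonzero unless $y=0$. This proves~(D3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:construction}]
We have verified (R1), (R2) and the equality $q\phi_+=q\phi_-$. Apply Lemma~\ref{lem:bound} to $(E,K)$ and use~\eqref{eq:Ksignature}. For every $\chi$ which factors through neither $\phi_+$ nor $\phi_-$, we obtain
\[
|\sigma(M,\chi)|\ge4A-c-3g^2.
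\]
So (R3) holds for all large~$A$. Now apply Lemma~\ref{lem:hyperbolic}. The resulting hyperbolic manifolds have unbounded $\max_\chi|\sigma|$ as $A$ grows, so infinitely many of them are distinct.
\end{proof}

\section{Obstructions to embedding in the 4-sphere}\label{sec:obstructions}

In this section we prove the following result, assuming Theorem~\ref{thm:C}, and deduce Theorems~\ref{thm:A} and~\ref{thm:B}.

\begin{theorem}\label{thm:obstruction}
Let $\phi_\pm$ be a rigid splitting of $M$, and let $\theta$ be a finite dimensional unitary representation of $\pi_1M$ which factors through both $\phi_+$ and~$\phi_-$. Then for every locally flat embedding of $M$ in a homology 4-sphere $\Sigma$, the representation $\theta$ extends over~$\pi_1\Sigma$.
\end{theorem}

\subsection{Comparison with a definite filling}

\begin{proposition}\label{prop:comparison}
Suppose $(M,\phi)$ has a definite filling~$W$. Let $X$ be a rational homology 4-ball bounded by $M$, such that $H_1(M)\to H_1(X)$ is surjective and has the same kernel as $\phi_*\colon H_1(M)\to H_1(F)$. Then the following hold.
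\begin{enumerate}
\item For every $n\ge1$, the composite $\pi_1M\to F\to F/F_n$ extends over~$\pi_1X$.
\item For every finite dimensional unitary representation $\theta$ of $F$, the composite $\theta\phi$ extends over~$\pi_1X$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove (1) by induction. The case $n=1$ is the hypothesis. Suppose an extension is given for some $n\ge1$. Then the covers $M_n$, $W_n$ and $X_n$ are defined and connected, and $\partial W_n=M_n=\partial X_n$.

We have $H_1(X,M;\Z_3)=0$. By Lemma~\ref{lem:covers}, $H_1(X_n,M_n)$ vanishes with $\Z_3$ coefficients and with $\Q$ coefficients. Hence $H_1(M_n)\to H_1(X_n)$ is surjective with these coefficients, and $b_3(X_n)=0$ by duality. The same holds for~$W_n$. The intersection form of $W_n$ is nonsingular over $\Q$, so $H_1(M_n;\Q)\to H_1(W_n;\Q)$ is also injective. Thus $b_1(W_n)=b_1(M_n)$.

The closed manifold $W_n\cup-X_n$ is a finite cover of the rational homology sphere $W\cup-X$, so its signature is zero. By (D3) and Novikov additivity,
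\[
b_2(X_n)\ge|\sign X_n|=|\sign W_n|=b_2(W_n).
\]
Both $X_n$ and $W_n$ have Euler characteristic $|F/F_n|$. It follows that
\[
b_1(X_n)\ge b_1(W_n)=b_1(M_n).
\]
Write $\overline H_1$ for first homology modulo torsion. By this inequality, the surjection
\begin{equation}\label{eq:modthree}
\overline H_1(M_n)\otimes\Z_3\longrightarrow\overline H_1(X_n)\otimes\Z_3
\end{equation}
is an isomorphism.

Let $N_M\subset\pi_1M_n$ and $N_X\subset\pi_1X_n$ be the kernels of the projections onto the two sides of~\eqref{eq:modthree}. They are characteristic subgroups, and hence they are normal in $\pi_1M$ and $\pi_1X$, respectively. The groups $\pi_1M/N_M$ and $\pi_1X/N_X$ are extensions of $F/F_n$ by the two sides of~\eqref{eq:modthree}. So the inclusion induces an isomorphism
\[
\pi_1M/N_M\cong\pi_1X/N_X.
\]
Since $F_n$ is free, $H_1(F_n)$ is torsion free. Therefore the map $\pi_1M_n\to F_n/F_{n+1}=H_1(F_n)\otimes\Z_3$ kills~$N_M$. Thus $\pi_1M\to F/F_{n+1}$ factors through $\pi_1M/N_M$, and it extends over~$\pi_1X$. This proves~(1).

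For (2), let $G$ be the pushout of $\pi_1X\leftarrow\pi_1M\to F$, and let $f\colon F\to G$ be the natural map. The group $G$ is finitely generated. The map $H_1(F)\to H_1(G)$ is surjective because $H_1(M)\to H_1(X)$ is. By~(1), each projection $F\to F/F_n$ factors through $f$, and hence so does every homomorphism of $F$ to a finite 3-group. By Theorem~\ref{thm:C}, $\theta$ factors through~$f$. Restrict the resulting representation of $G$ to~$\pi_1X$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:obstruction}}

The submanifold $M$ separates $\Sigma$ into two compact 4-manifolds $X_+$ and~$X_-$. The Mayer--Vietoris sequence gives
\begin{equation}\label{eq:MV}
H_i(M)\cong H_i(X_+)\oplus H_i(X_-),\qquad i=1,2.
\end{equation}
So $H_2(X_\pm)=0$, and $H_1(X_\pm)$ is a quotient of $H_1(M)=(\Z_3)^{2g}$. By duality $b_3(X_\pm)=0$. Thus $X_\pm$ is a rational homology ball, and $\dim H_2(X_\pm;\Z_3)\le2g$. Orient each $X_\pm$ so that its boundary is~$M$.

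Let $\Lambda_\pm\subset H^1(M;\Z_3)$ be the subspace of classes which extend over~$X_\pm$. By Lemma~\ref{lem:bound}, $|\sigma(M,\chi)|\le6g$ for $\chi\in\Lambda_\pm$. By (R3), each $\Lambda_\pm$ lies in the union of the two $g$-dimensional subspaces $\phi_+^*H^1(F;\Z_3)$ and $\phi_-^*H^1(F;\Z_3)$. A subspace which lies in a union of two subspaces lies in one of them. By~\eqref{eq:MV}, $\Lambda_+$ and $\Lambda_-$ are complementary in a space of dimension~$2g$. After exchanging $X_+$ and $X_-$ if necessary, we conclude that
\[
\Lambda_\pm=\phi_\pm^*H^1(F;\Z_3).
\]
Equivalently, $H_1(M)\to H_1(X_\pm)$ has the same kernel as~$(\phi_\pm)_*$. By Proposition~\ref{prop:comparison}, $\theta$ extends over both $\pi_1X_+$ and~$\pi_1X_-$. By the Seifert--van Kampen theorem, it extends over~$\pi_1\Sigma$.\qed

\subsection{Proofs of Theorems~\ref{thm:A} and~\ref{thm:B}}

For an admissible $q\colon F\to Q$, let $M$ be one of the manifolds given by Theorem~\ref{thm:construction}. Write $\pi\colon\pi_1M\to Q$ for the epimorphism $q\phi_+=q\phi_-$. By Lemma~\ref{lem:embeds}, $M$ embeds smoothly in a smooth homology 4-sphere. Now consider any locally flat embedding of $M$ in a homology 4-sphere~$\Sigma$. By Theorem~\ref{thm:obstruction}, $\theta\pi$ extends over $\pi_1\Sigma$ for every finite dimensional unitary representation $\theta$ of~$Q$.

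\begin{proof}[Proof of Theorem~\ref{thm:A} and Theorem~\ref{thm:B}(2)]
Take $Q=A_{2g+1}$ as in~\eqref{eq:alternating}, and let $\theta$ be faithful. Then $\pi$ factors through the image of $\pi_1M\to\pi_1\Sigma$, so this image maps onto~$A_{2g+1}$. In particular $\Sigma$ is not simply connected. For $g=2$ we have $H_1(M)\cong(\Z_3)^4$, and Theorem~\ref{thm:A} follows. Every finite group embeds in $A_{2g+1}$ for some even $g$, and this gives Theorem~\ref{thm:B}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}(1)]
Let $Q$ be the free product of $9m$ copies of $A_5$, amalgamated along the subgroup generated by $w=(2,3)(4,5)$. Using the two generators in~\eqref{eq:alternating} for each copy, we obtain an admissible epimorphism onto $Q$ with $g=18m$.

Regard $A_5$ as the icosahedral subgroup of $SO(3)\subset U(3)$. The rotations about the axis of $w$ form a circle which commutes with~$w$. Conjugating each copy of $A_5$ by its own element of this circle gives a family of representations $Q\to U(3)$ parametrized by~$(S^1)^{9m}$. They are pairwise distinct, because $A_5$ has trivial centralizer in~$SO(3)$. Since $\pi$ is surjective, the image of the restriction map
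\[
\Hom(\pi_1\Sigma,U(3))\longrightarrow\Hom(\pi_1M,U(3))
\]
has dimension at least~$9m$. If $\pi_1\Sigma$ is generated by $k$ elements, then the domain is a real algebraic set of dimension at most~$9k$. A polynomial map does not raise dimension, so $k\ge m$.
\end{proof}

\section{Extending unitary representations}\label{sec:extension}

In this section we prove Theorem~\ref{thm:C}. Let $F=\langle x_1,\ldots,x_g\mid x_1^p,\ldots,x_g^p\rangle$, let $f\colon F\to G$ satisfy its hypotheses (1) and~(2), and fix $\theta\colon F\to U(n)$.

Let $C\subset\Hom(F,U(n))$ consist of the representations which send each $x_i$ to a conjugate of~$\theta(x_i)$. As a product of conjugacy classes, $C$ is a closed connected real analytic manifold. Let $d$ be its dimension. It is also a real algebraic set, since a unitary conjugacy class is specified by a characteristic polynomial. Put
\[
R=\{\rho\in\Hom(G,U(n))\mid\rho f\in C\},\qquad r\colon R\to C,\quad r(\rho)=\rho f.
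\]
Then $R$ is a compact real algebraic set and $r$ is a polynomial map. We will show that $r$ is surjective.

Choose $\delta\in C$ with values in the diagonal matrices. Its image $P$ is a finite abelian $p$-group. By hypothesis~(2), $\delta=\delta'f$ for a diagonal representation $\delta'\in R$. By hypothesis~(1), there is only one such~$\delta'$. If $d=0$ we are done, so we assume $d>0$.

\subsection{Near a diagonal representation}

\begin{lemma}\label{lem:local}
The map $r$ takes an open neighborhood of $\delta'$ in $R$ homeomorphically onto an open neighborhood of $\delta$ in~$C$.
\end{lemma}

\begin{proof}
By hypothesis~(1), $G$ is generated by $f(F)$ and finitely many elements $z_1,\ldots,z_m$ of~$[G,G]$. In $G$ we can write $z_j=c_j$, where $c_j$ is a product of commutators of words in the $x_i$ and~$z_k$. Let
\[
G'=\langle x_1,\ldots,x_g,z_1,\ldots,z_m\mid x_i^p,\ z_jc_j^{-1}\rangle.
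\]
Then $f$ factors as $F\to G'\to G$. The second map is surjective, and so is $H_1(F)\to H_1(G')$.

We first deform $\delta'$ as a representation of~$G'$. Evaluating the words $z_jc_j^{-1}$ defines a real analytic map $C\times U(n)^m\to U(n)^m$. The point $(\delta,1,\ldots,1)$ corresponds to $\delta'$ and is sent to the identity. The derivative there in the $z$ directions is the matrix of Fox derivatives
\[
\bigl(\partial(z_jc_j^{-1})/\partial z_k\bigr)_{j,k}
\]
over $\Z[P]$, acting on $\mathfrak u(n)^m$ by the adjoint action. This matrix augments to the identity. It is invertible over $\Z_p[P]$, since the augmentation ideal of that ring is nilpotent. Hence it has nonzero determinant as an endomorphism of the abelian group $\Z[P]^m$, and it is invertible over~$\Q[P]$. By the analytic implicit function theorem, the representations of $G'$ near $\delta'$ which restrict to points of $C$ form an analytic family~$\rho_s$. Here $s$ ranges over a connected neighborhood of $\delta$ in $C$, and $\rho_s$ restricts to~$s$. It remains to show that each $\rho_s$ factors through~$G$.

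\begin{assertion}
Every homomorphism $\lambda$ of $G'$ to a finite $p$-group $P'$ factors through~$G$.
\end{assertion}

By hypothesis~(2), there is a homomorphism $\lambda'\colon G'\to G\to P'$ which agrees with $\lambda$ on~$F$. The image of $(\lambda,\lambda')\colon G'\to P'\times P'$ is a finite $p$-group. It is generated by the image of $F$, because $H_1(F)\to H_1(G')$ is surjective. So it lies in the diagonal, and $\lambda=\lambda'$. This proves the assertion.

Choose analytic coordinates $s_1,\ldots,s_d$ on $C$ centered at $\delta$, and let $\mathfrak m$ be the ideal which they generate. For each $k\ge1$, the Taylor expansion of $\rho_s$ defines a homomorphism
\[
G'\longrightarrow GL_n\bigl(\C[s_1,\ldots,s_d]/\mathfrak m^k\bigr).
\]
Let $\Gamma$ be its image, and let $\Gamma'$ be the kernel of the map $\Gamma\to P$ given by the constant term. Then $\Gamma'$ is finitely generated and unipotent in characteristic zero, so it is torsion free and nilpotent. By Gruenberg's theorem~\cite{Gruenberg}, such a group is residually a finite $p$-group. Hence the subgroups $\cP^i\Gamma'$ have trivial intersection. They are normal and of $p$-power index in $\Gamma$, so $\Gamma$ is residually a finite $p$-group as well.

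Let $y\in\Ker\{G'\to G\}$. By the assertion, $y$ has trivial image in~$\Gamma$. As this holds for all $k$, the analytic function $s\mapsto\rho_s(y)$ has constant Taylor series~$1$ at~$\delta$. Thus $\rho_s(y)=1$ for all~$s$.
\end{proof}

\subsection{Away from the diagonal representations}

From now on, homology and cohomology have $\Z_2$ coefficients. The next lemma is a simple case of localization. We include a proof.

\begin{lemma}\label{lem:localization}
Let a torus $T$ act on a $d$-ball $B$ and on a compact polyhedral pair $(Z,Z_0)$ of dimension at most~$d$. Suppose there is an equivariant map $Z\to\mathcal E\setminus\{0\}$, where $\mathcal E$ is a complex representation of $T$ whose Euler class $e\in H^*(BT)$ is nonzero. Then every equivariant map $r\colon(Z,Z_0)\to(B,\partial B)$ induces zero on $H^d$, and hence on~$H_d$.
\end{lemma}

\begin{proof}
Write $H_T^*$ for Borel equivariant cohomology. Since $H^*(B,\partial B)$ is concentrated in degree $d$, its generator $u$ lifts to a class $u_T\in H^d_T(B,\partial B)$. The map to $\mathcal E\setminus\{0\}$ shows that $e$ vanishes in~$H^*_T(Z)$. Thus $e\cdot r^*u_T=0$ in $H^*_T(Z,Z_0)$.

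The spectral sequence for $H_T^*(Z,Z_0)$ has $E_2^{a,b}=H^a(BT)\otimes H^b(Z,Z_0)$. This vanishes for $b>d$, so no differential enters the row $b=d$. We obtain an $H^*(BT)$-linear edge homomorphism
\[
H_T^{a+d}(Z,Z_0)\longrightarrow E_\infty^{a,d}\subset H^a(BT)\otimes H^d(Z,Z_0).
\]
It sends $r^*u_T$ to $1\otimes r^*u$. Therefore $e\otimes r^*u=0$, and so $r^*u=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}

We need two facts from real algebraic geometry. First, a semialgebraic set has the same dimension as its Zariski closure \cite[\S2.8]{BCR}. Second, in a semialgebraic triangulation of a compact real algebraic set $Z$ of dimension $d$, the sum of all $d$-simplices is a cycle modulo two (\cite{BH}; see \cite[Chapter~11]{BCR}). We denote its class by $[Z]\in H_d(Z)$.

The diagonal torus $T\subset U(n)$ acts on $R$ and $C$ by conjugation, and $r$ is equivariant. Let $B$ be the set of points of $C$ within distance $\epsilon$ of $\delta$, in the Euclidean metric on tuples of matrices. For small $\epsilon$, this is a $T$-invariant semialgebraic closed $d$-ball. Since $C$ contains only finitely many diagonal representations, we may assume that $\delta$ is the only one in~$B$. By Lemma~\ref{lem:local}, we may also assume that the component $B'$ of $r^{-1}(B)$ which contains $\delta'$ is mapped homeomorphically onto~$B$. The set $B'$ is semialgebraic of dimension~$d$. It is $T$-invariant, because $T$ fixes~$\delta'$.

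Let $Z\subset R$ be the Zariski closure of~$B'$. It is a compact $T$-invariant real algebraic set of dimension~$d$. Write
\[
Z\cap r^{-1}(B)=B'\sqcup Z',\qquad Z'_0=Z'\cap r^{-1}(\partial B).
\]
The set $Z'$ contains no diagonal representation, since such a representation would restrict to $\delta$ and hence equal~$\delta'$. Consider the off-diagonal entries of the matrices $\rho(y)$, where $y$ runs over a finite generating set of~$G$. They define an equivariant map $Z'\to\mathcal E\setminus\{0\}$, where each weight of $\mathcal E$ has the form $t_i-t_j$ with $i\ne j$. The Euler class of $\mathcal E$ is the product of these weights. It is nonzero in $H^*(BT)=\Z_2[t_1,\ldots,t_n]$. By Lemma~\ref{lem:localization},
\begin{equation}\label{eq:zero}
r_*\colon H_d(Z',Z'_0)\longrightarrow H_d(B,\partial B)\quad\text{is zero.}
\end{equation}

Triangulate $Z$ compatibly with the subsets above. The image of $[Z]$ in
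\[
H_d\bigl(Z,Z\setminus r^{-1}(\Int B)\bigr)\cong H_d(B',\partial B')\oplus H_d(Z',Z'_0)
\]
has the fundamental class of $B'$ as its first component. By~\eqref{eq:zero}, the image of $r_*[Z]$ in $H_d(C,C\setminus\Int B)\cong H_d(B,\partial B)$ is the generator. So $r_*[Z]\ne0$ in~$H_d(C)$. The complement of a point in the closed connected $d$-manifold $C$ has trivial~$H_d$. Hence $r(Z)=C$. In particular $\theta=\rho f$ for some $\rho\in R$, which proves Theorem~\ref{thm:C}.\qed

\end{document}
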